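\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\Pc}{P_{\mathfrak c}}
\newcommand{\Ps}{P_{\mathfrak s}}
\newcommand{\Hc}{\bH^{\mathfrak c}}
\newcommand{\Aw}{\mathfrak A_w}
\newcommand{\dd}{\,\mathrm d}

\title[Inertial Manifolds on the Three-Sphere]{Inertial Manifolds for the Navier--Stokes Equations on the Three-Sphere, and Applications to Magnetohydrodynamics}
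\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article solves the inertial manifold problem for the three-dimensional Navier--Stokes equations on the round sphere $\mathbb S^3$, with the usual viscosity and an arbitrary time-independent $L^2$ force. For every bound $R$, a Lipschitz graph over finitely many Stokes modes is constructed. It contains all the complete solutions bounded by $R$ in $H^1$, and it tracks at any prescribed exponential rate all the forward solutions obeying that bound.

As a consequence, an inertial manifold that tracks every Leray--Hopf solution exists {\it if and only if} the weak global attractor is bounded in $H^1$. Lack of regularity is thus the only possible obstruction.

The same results are proved for the magnetohydrodynamic equations, whatever the ratio of the two diffusivities. On $\mathbb S^2$ the regularity condition always holds, and these equations have an inertial manifold for every force.

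The spectral gap condition fails in all these cases. It is bypassed by an explicit change of variables that removes the non-resonant part of the transport. The manifold is then obtained as the pullback limit of a family of backward-forward problems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article, we ask whether the small scales of a three-dimensional viscous flow are, after a transient, an exact function of finitely many large ones. The graph of such a function is an {\it inertial manifold} (IM) when it is Lipschitz, positively invariant and exponentially attracting. The long-time dynamics then reduces to a system of ordinary differential equations. IMs were introduced by Foias, Sell and Temam \cite{FST88}; see \cite{Zel14} for a survey.

The classical construction requires gaps in the spectrum of the dissipative operator that are large compared with the nonlinearity. For the Navier--Stokes equations, the gap at wave number $n$ should exceed a large multiple of $n$, which does not happen. The spatial averaging method of Mallet-Paret and Sell \cite{MS88} relaxes this requirement for nonlinearities that lose no derivative. It gives IMs on the three-torus for regularized fluid models, such as the modified Leray-$\alpha$ model \cite{Kos18} and the equations with hyperviscosity $(-\Delta)^\beta$, $\beta\ge3/2$ \cite{GG18}. Without some structure of this kind, a parabolic equation may have no IM at all \cite{EKZ13}.

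A second line of work changes the unknown so as to weaken the advection. It succeeded in one space dimension in the works of Kukavica \cite{Kuk03} and of Kostianko and Zelik \cite{KZ17}. Early attempts for two-dimensional flows \cite{Kwa92,TW93} were shown to be incorrect in \cite{KZ22}. Recently, Ingimarson, Kukavica and Xu \cite{IKX26} constructed an IM for the scalar vorticity equation on $\mathbb S^2$. Theirs is the closest earlier result.

For the three-dimensional equations with the usual viscosity, it is known that invariant sets bounded in $H^1$ have finite dimension \cite{CFT85}. The same is true in magnetohydrodynamics (MHD) \cite{ST83}. We know of no published result that places these sets on an invariant Lipschitz manifold for general forces, in any geometry, even when regularity is assumed.

The purpose of this article is to prove such a result on $\mathbb S^3$. Theorem~\ref{thm:main} does so for every bounded family of strong solutions, with no smallness assumption. Theorem~\ref{thm:LH} deduces a necessary and sufficient condition for the existence of an IM that tracks all weak solutions. Both theorems cover the MHD equations, and Corollary~\ref{cor:2D} gives an IM for these equations on $\mathbb S^2$ without any condition. We do not prove that three-dimensional solutions are regular, and we say nothing about the flat torus.

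We take the overall scheme from \cite{IKX26}: change variables so that the large part of the transport becomes skew-symmetric within each harmonic degree, modify the new equation outside a bounded set, and solve a terminal-value problem. The separation of an operator on the sphere into resonant and non-resonant parts goes back to Weinstein \cite{Wei77}. Two further difficulties arise here.
\begin{itemize}
\item[(i)] The unknown is a constrained vector field, so the operators to be averaged are matrix-valued and nonlocal. We overcome this by working with Cartesian components. The Leray projector then commutes exactly with the decomposition into scalar spherical harmonics, and commutes with the transport up to a bounded operator.
\item[(ii)] In MHD, two unrelated spectra are coupled by first-order terms of arbitrary size. A preliminary transformation of order $-1$ decouples them.
\end{itemize}

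The article is organized as follows. Section~\ref{sec:frame} sets up the equations. The change of variables is built in Section~\ref{sec:gauge}. Section~\ref{sec:IM} states and proves the result on strong solutions, and Section~\ref{sec:LH} applies it to Leray--Hopf solutions. Standard parabolic estimates are collected in Appendix~\ref{app}.

\section{Navier--Stokes and MHD Equations on Spheres, and Functional Framework}\label{sec:frame}

Let $\mathbb S^d\subset\mathbb R^{d+1}$ be the unit sphere and $\bL:=L^2(\mathbb S^d;\mathbb R^{d+1})$. Let $H\subset\bL$ be the closure of the smooth, tangent, divergence-free fields, and let $\Pi:\bL\to H$ be the orthogonal projector. The Stokes operator $A$ is the Hodge Laplacian restricted to $H$.

For a field $a\in H$, we denote by $X_a:=a\cdot\nabla$ the derivative along $a$, acting on each Cartesian component. It is skew-symmetric on $\bL$. The tangential part of $X_ah$ is the covariant derivative $\nabla_ah$ when $h$ is tangent. We put $T_a:=\Pi X_a\Pi$. The Navier--Stokes equations read
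\begin{equation}\label{NS}
\partial_tu+\nu Au+T_uu=f,
\end{equation}
and the MHD equations read
\begin{equation}\label{MHD}
\partial_tu+\nu Au+T_uu-T_bb=f,\qquad \partial_tb+\kappa Ab+T_ub-T_bu=g.
\end{equation}
We write both systems as
\begin{equation}\label{E}\tag{$\mathcal E$}
\partial_tU+\cA U+\cT_UU=\mathbf f.
\end{equation}
For \eqref{NS}, the phase space is $\bH=H$, and $\cA=\nu A$, $\cT_u=T_u$. For \eqref{MHD}, it is $\bH=H\times H$, and
\[
\cA=\begin{pmatrix}\nu A&0\\0&\kappa A\end{pmatrix},\qquad
\cT_{(u,b)}=T_uI_2-T_b\mathsf S,\qquad \mathsf S:=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
In both cases $\cT_U$ is skew-symmetric. For \eqref{NS} we set $\kappa:=\nu$.

\medskip
{\bf Standing Hypothesis.} {\it The dimension $d$ is $2$ or $3$, the diffusivities $\nu,\kappa$ are positive, and $\mathbf f\in\bH$ does not depend on time.}
\medskip

Let $\Delta$ be the scalar Laplace--Beltrami operator, acting on each component. Let $E_n$ be the projector of $\bL$ onto the fields whose components are spherical harmonics of degree $n$. Thus $-\Delta=n(n+d-1)$ on $E_n\bL$.

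\begin{lem}\label{lem:Pi}
The projector $\Pi$ commutes with every $E_n$. Moreover $H=\bigoplus_{n\ge1}E_nH$, and $A$ acts on $E_nH$ as multiplication by $\alpha_n:=(n+1)(n+d-2)$.
\end{lem}

\begin{proof}
For a tangent field $u$, two applications of the Gauss formula give
\[
\Delta u=\operatorname{tr}\nabla^2u-u-2(\operatorname{div}u)x.
\]
By the Weitzenb\"ock formula, the Hodge Laplacian is $-\operatorname{tr}\nabla^2+(d-1)$. Hence $Au=-\Delta u+(d-2)u$ for smooth $u\in H$. Now $H$ has an orthonormal basis of smooth eigenfields of $A$. Each of them is an eigenfunction of $\Delta$, and so lies in some $E_n\bL$. Finally $n\neq0$, since a nonzero constant field is not tangent.
\end{proof}

We set
\[
\Lambda:=\sum_n(n+1)E_n,\qquad \|U\|_s:=\|\Lambda^sU\|,\qquad P_K:=\sum_{n\le K}E_n,\qquad \sigma:=7/4.
\]
The norms $\|\cdot\|_s$ are Sobolev norms, and $\bH^s$ denotes the corresponding scale. The H\"older and Sobolev inequalities give
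\begin{align}
&\|\cT_UV\|\le C\|U\|_{L^\infty}\|V\|_1,\qquad \|\cT_UV\|\le C\|U\|_{3/4}\|V\|_\sigma,\label{bil}\\
&\|(I-P_K)U\|_{L^\infty}\le C(K+1)^{-1/8}\|U\|_\sigma,\qquad K\ge0.\label{tail}
\end{align}
Here we have used $H^{3/4}\subset L^4$ and $H^{13/8}\subset L^\infty$.

A {\it strong solution} of \eqref{E} is a mild solution that is continuous in $\bH^{3/4}$. Strong solutions become continuous in $\bH^\sigma$ at once. A bound in $\bH^1$ on a time interval of length one gives a bound in $\bH^\sigma$ at the end of that interval; see Lemma~\ref{lem:A}.

The spectrum of $\cA$ has gaps of the size of the wave number, but no larger.

\begin{lem}\label{lem:gap}
There is $c_0>0$, depending only on $\nu$ and $\kappa$, such that for arbitrarily large $\theta$,
\begin{equation}\label{gap}\tag{G}
|\lambda-\theta|\ge c_0\bigl(n+1+\sqrt\theta\bigr)\qquad\text{for all } n\ge1\text{ and }\lambda\in\{\nu\alpha_n,\kappa\alpha_n\}.
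\end{equation}
\end{lem}

\begin{proof}
Since $\sqrt{\alpha_{n+1}}-\sqrt{\alpha_n}\ge1$, a unit interval contains at most $k=k(\nu,\kappa)$ of the numbers $\sqrt\lambda$. Every unit interval therefore contains a point $\sqrt\theta$ at distance at least $1/(2k+2)$ from all of them. We conclude by writing $|\lambda-\theta|=|\sqrt\lambda-\sqrt\theta|(\sqrt\lambda+\sqrt\theta)$ and using $2\alpha_n\ge(n+1)^2$.
\end{proof}

Given such a $\theta$, we denote by $\Pc$ the spectral projector of $\cA$ for the eigenvalues below $\theta$. We put $\Ps:=I-\Pc$ and $\Hc:=\Pc\bH$. In each component, $\Pc$ keeps the degrees up to some cut-off. The two cut-offs coincide when $\nu=\kappa$.

\section{Removal of the Non-Resonant Transport: Commutator Estimates, Homological Equation and Analytic Formulas}\label{sec:gauge}

\subsection{Commutator estimates}

\begin{defi}
An operator has {\rm order} $m$ if it is bounded from $H^{s+m}$ to $H^s$ for every real $s$. We write $\mathsf M\equiv\mathsf M'$ if $\mathsf M-\mathsf M'$ has order $0$. We put
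\[
\mathsf M^{(j)}:=\sum_nE_{n+j}\mathsf ME_n,
\]
and call $\mathsf M$ {\rm banded} if $\mathsf M^{(j)}=0$ for all but finitely many $j$.
\end{defi}

A banded operator has order $m$ exactly when $\|\mathsf ME_n\|\le C(n+1)^m$. In that case each $\mathsf M^{(j)}$ has order $m$. Moreover, $[\Lambda^s,\mathsf M]$ has order $m+s-1$ and $[A,\mathsf M]$ has order $m+1$.

\begin{lem}\label{lem:comm}
Let $a,b\in P_KH$.
\begin{itemize}
\item[(i)] $T_a$ has order $1$, and $T_a^{(j)}=0$ for $|j|>K+1$. With $C$ independent of $K$,
\begin{equation}\label{decay}
\|T_a^{(j)}E_n\|\le C(1+|j|)^{-1/8}(n+1)\|a\|_\sigma.
\end{equation}
\item[(ii)] For all $j$ and $l$, the commutator $[T_a^{(j)},T_b^{(l)}]$ has order $1$.
\end{itemize}
\end{lem}

\begin{proof}
Multiplication by a coordinate $x_i$ splits as $x_i^++x_i^-$, where $x_i^\pm$ is bounded and shifts the degree by $\pm1$. The rotations $L_{ik}:=x_i\partial_k-x_k\partial_i$ preserve the degree and have order $1$. Since $a\cdot x=0$ and $|x|=1$,
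\begin{equation}\label{words}
X_a=\sum_{i,k}x_ia_kL_{ik}.
\end{equation}
The $a_k$ are polynomials of degree at most $K$, so $X_a$ shifts the degree by at most $K+1$. By Lemma~\ref{lem:Pi}, $T_a^{(j)}=\Pi X_a^{(j)}\Pi$. In particular, for $|j|\ge2$ the field $P_{|j|-2}\,a$ does not contribute to $T_a^{(j)}$. Then \eqref{decay} follows from \eqref{bil} and \eqref{tail}, and (i) is proved.

For (ii), we treat first the scalar operators $X_a$, and then the projector.

\medskip
{\bf Step 1.} The parts of the identity $[x_i,x_k]=0$ that shift the degree by $\pm2$ and by $0$ give
\begin{equation}\label{xx}
[x_i^\pm,x_k^\pm]=0,\qquad [x_i^+,x_k^-]+[x_i^-,x_k^+]=0.
\end{equation}
From the eigenvalues of $\Delta$ we get $[-\Delta,x_i]\equiv2(x_i^+-x_i^-)\Lambda$. The operators $[[-\Delta,x_i],x_k]=-2\nabla x_i\cdot\nabla x_k$ and $[\Lambda,x_k]$ have order $0$. Hence $[x_i^+-x_i^-,x_k]$ has order $-1$. By \eqref{xx}, its degree-preserving part is $2[x_i^+,x_k^-]$. Thus all the commutators among the $x_i^\pm$ have order $-1$.

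The commutator of a rotation with $x_i^\pm$ is a linear combination of the $x_k^\pm$. The commutator of two rotations is a linear combination of rotations. By \eqref{words}, $X_a^{(j)}$ is a finite sum of products of operators $x_i^\pm$ with a single rotation. The Leibniz rule now shows that $[X_a^{(j)},X_b^{(l)}]$ has order $1$.

\medskip
{\bf Step 2.} For smooth $h\in H$ we have
\[
X_ah=\nabla_ah-(a\cdot h)x=[a,h]+\nabla_ha-(a\cdot h)x.
\]
The Lie bracket $[a,h]$ of two divergence-free fields belongs to $H$, and the last two terms contain no derivative of $h$. So $(I-\Pi)X_a\Pi$ is bounded, and by skew-symmetry so is $\Pi X_a(I-\Pi)$. These operators are banded, hence of order $0$. By Lemma~\ref{lem:Pi}, the same is true with $X_a^{(j)}$ in place of $X_a$. Consequently,
\[
T_a^{(j)}T_b^{(l)}=\Pi X_a^{(j)}X_b^{(l)}\Pi-\Pi X_a^{(j)}(I-\Pi)X_b^{(l)}\Pi\equiv\Pi X_a^{(j)}X_b^{(l)}\Pi,
\]
and (ii) follows from Step 1.
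\end{proof}

\subsection{Homological equation, and analytic formulas for the change of variables}

Fix $K\ge1$ and put $J:=I-P_K$. For $a\in P_KH$ we define
\begin{equation}\label{ZY}
\boxed{\;Z_a^\pm:=J\sum_{\pm j>0}\frac1{2j}\,T_a^{(j)}\Lambda^{-1}J,\qquad Y_a:=JT_a\Lambda^{-2}J.\;}
\end{equation}
These operators have orders $0$ and $-1$ respectively. Since they are banded, the factors $J$ alter them on finitely many degrees only. From
\[
\alpha_{n+j}-\alpha_n=2j(n+1)+j(j+d-3)
\]
we obtain the homological equation
\begin{equation}\label{hom}
[A,Z_a^\pm]\equiv\sum_{\pm j>0}T_a^{(j)}.
\end{equation}
Only the resonant part $T_a^{(0)}$ of the transport is missing from the right-hand sides. Lemma~\ref{lem:comm}(ii) gives, in addition,
\begin{equation}\label{ZT}
[Z_a^\pm,T_b^{(l)}]\equiv0.
\end{equation}

Now let $p\in P_K\bH$, with $p=a$ for \eqref{NS} and $p=(a,b)$ for \eqref{MHD}. We define three operators on $\bH$ as follows.
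\begin{center}
\begin{tabular}{llll}
\toprule
system & $\cW$ & $\cZ^\pm$ & $\cY$\\
\midrule
\eqref{NS} & $T_a$ & $\nu^{-1}Z_a^\pm$ & $0$\\[2pt]
\eqref{MHD}, $\nu=\kappa$ & $T_aI_2-T_b\mathsf S$ & $\nu^{-1}(Z_a^\pm I_2-Z_b^\pm\mathsf S)$ & $0$\\[2pt]
\eqref{MHD}, $\nu\ne\kappa$ & $T_aI_2$ & $\operatorname{diag}(\nu^{-1},\kappa^{-1})Z_a^\pm$ & $\dfrac1{\kappa-\nu}\begin{pmatrix}0&Y_b\\-Y_b&0\end{pmatrix}$\\
\bottomrule
\end{tabular}
\end{center}
The transformation and the resonant transport are then
\begin{equation}\label{Gdef}
\boxed{\;G(p):=e^{\cZ^-}e^{\cZ^+}e^{\cY},\qquad D(p):=\cW^{(0)}.\;}
\end{equation}
The generators are linear in $p$, which ranges over a finite-dimensional space. So $G(p)^{\pm1}$ depend smoothly on $p$ in every $\mathcal L(\bH^s)$.

\begin{prop}\label{prop:gauge}
Let $\rho>0$. There are $M\ge1$ and $K_0\ge1$, depending only on $\rho,\nu,\kappa$, such that the following holds for all $K\ge K_0$, all $p\in P_K\bH$ with $\|p\|_\sigma\le\rho$, and all $s\in[0,2]$.
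\begin{itemize}
\item[(i)] $P_KG(p)=G(p)P_K=P_K$, and $\|G(p)^{\pm1}\|_{\mathcal L(\bH^s)}\le M$.
\item[(ii)] For every $\theta$ as in Lemma~\ref{lem:gap}, the compression $\Ps G(p)\Ps$ is invertible on $\Ps\bH^s$, and its inverse has norm at most $M$.
\item[(iii)] $D(p)$ is linear in $p$, skew-symmetric, and commutes with $\Lambda$ and $\cA$. Moreover, $\|D(p)h\|\le M\|h\|_1$.
\item[(iv)] There is a smooth map $\mathcal R:P_K\bH\to\mathcal L(\bH)$ such that
\begin{equation}\label{conj}
G(p)(\cA+\cT_p)G(p)^{-1}=\cA+D(p)+\mathcal R(p).
\end{equation}
\end{itemize}
\end{prop}

What matters is that $M$ does not depend on $K$. The norm of $\mathcal R(p)$ may depend on it.

\begin{proof}
(i) If $n>K$ and $|j|\le K+1$, then $n+j+1\le2(n+1)$. Together with \eqref{decay}, this gives
\[
\|JT_a^{(j)}\Lambda^{-1}J\|_{\mathcal L(H^s)}\le C(1+|j|)^{-1/8}\|a\|_\sigma.
\]
Summing over $|j|\le K+1$, we obtain
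\begin{equation}\label{genbounds}
\|\cZ^\pm\|_{\mathcal L(\bH^s)}\le C\rho,\qquad \|\cY\|_{\mathcal L(\bH^s)}\le C\rho K^{-1/8},
\end{equation}
with $C=C(\nu,\kappa)$. The identities involving $P_K$ are due to the factors $J$ in \eqref{ZY}.

(ii) The operator $\cZ^+$ raises the degree and $\cZ^-$ lowers it. Both are diagonal when the two cut-offs of $\Pc$ differ. Hence $e^{\pm\cZ^+}$ preserves the range of $\Ps$, and $e^{\pm\cZ^-}$ preserves the range of $\Pc$. It follows that $\Ps e^{\cZ^-}e^{\cZ^+}\Ps$ has the inverse $e^{-\cZ^+}\Ps e^{-\cZ^-}\Ps$, whose norm is at most $e^{2C\rho}$. By \eqref{genbounds}, $e^{\cY}-I$ is as small as we wish for large $K_0$. A Neumann series gives (ii).

(iii) $D(p)$ is the degree-preserving part of the skew-symmetric operator $\cW$, and it is diagonal when $\nu\ne\kappa$. The bound follows from \eqref{decay}.

(iv) For an operator $Z$ of order $0$, we use the formula
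\begin{equation}\label{duh}
e^Z\mathsf Me^{-Z}=\mathsf M+\int_0^1e^{tZ}[Z,\mathsf M]e^{-tZ}\dd t.
\end{equation}
It shows that $e^Z\mathsf Me^{-Z}\equiv\mathsf M$ if $[Z,\mathsf M]\equiv0$. Applied twice, it shows that $e^Z\mathsf Me^{-Z}\equiv\mathsf M+[Z,\mathsf M]$ if $[Z,[Z,\mathsf M]]\equiv0$.

Suppose first that $\nu\neq\kappa$. Since $AY_b\equiv Y_bA\equiv T_b$, we have $[\cY,\cA]\equiv T_b\mathsf S$. As $\cY$ has order $-1$, both $[\cY,[\cY,\cA]]$ and $[\cY,\cT_p]$ have order $0$. Therefore
\[
e^{\cY}(\cA+\cT_p)e^{-\cY}\equiv\cA+\cW.
\]
In the other two cases this relation is trivial.

Next put $\cW^\pm:=\sum_{\pm j>0}\cW^{(j)}$. By \eqref{hom}, $[\cZ^\pm,\cA]\equiv-\cW^\pm$. In each row of the table, the constant matrices occurring in $\cZ^\pm$ commute with those occurring in $\cW$. So \eqref{ZT} gives $[\cZ^\pm,\cW^{(l)}]\equiv0$ for every $l$. Conjugation by $e^{\cZ^+}$ thus turns $\cA+\cW$ into $\cA+\cW-\cW^+$, up to order $0$. Conjugation by $e^{\cZ^-}$ then gives $\cA+\cW-\cW^+-\cW^-=\cA+D(p)$, up to order $0$.

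Finally, by \eqref{duh}, each remainder is built from the exponentials and from operators of order $0$ that are polynomial in $p$. Hence $\mathcal R$ is smooth.
\end{proof}

\section{Inertial Manifolds for Bounded Families of Strong Solutions}\label{sec:IM}

\subsection{Main result}

We denote by $B_\rho$ the open ball of radius $\rho$ in $\bH^\sigma$. The notation of this section is summarized in Table~\ref{tab}.

\begin{table}[h]
\caption{Symbols used in Sections~\ref{sec:IM} and \ref{sec:LH}}\label{tab}
\begin{tabular}{ll}
\toprule
symbol & meaning\\
\midrule
$P_K$ & the degrees on which the change of variables depends\\
$\Pc$, $\Ps$ & the resolved and the slaved modes, separated at the level $\theta$\\
$\Psi$ & the change of variables, $V=\Psi(U)$\\
$\mathfrak F$, $S(t)$ & the nonlinearity and the semiflow of the prepared equation\\
$\Phi$, $\varphi$ & the slaving functions in the variables $V$ and $U$\\
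\bottomrule
\end{tabular}
\end{table}

\begin{thm}\label{thm:main}
Let $\rho>0$ and $\gamma>0$. There are a level $\theta\ge\gamma$ and a map $\varphi:\Hc\to\Ps\bH^\sigma$, Lipschitz on bounded sets, whose graph
\[
\mathfrak M:=\{\xi+\varphi(\xi)\mid\xi\in\Hc\}
\]
has the following properties.
\begin{itemize}
\item[(a)] A strong solution of \eqref{E} that starts on $\mathfrak M\cap B_\rho$ stays on $\mathfrak M$ as long as it stays in $B_\rho$.
\item[(b)] Every strong solution $U:\mathbb R\to B_\rho$ lies on $\mathfrak M$.
\item[(c)] Let $U$ be a strong solution with $\limsup_{t\to\infty}\|U(t)\|_\sigma<\rho$. Then there are $t_0$, $C$ and a strong solution $U_*:[t_0,\infty)\to\mathfrak M\cap B_\rho$ such that
\[
\|U(t)-U_*(t)\|_\sigma\le Ce^{-\theta t},\qquad t\ge t_0.
\]
\end{itemize}
\end{thm}

By Lemma~\ref{lem:A}, a suitable $\rho=\rho(R)$ covers all the solutions bounded by $R$ in $\bH^1$.

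\begin{cor}\label{cor:form}
Let $\mathcal K$ be a bounded subset of $\bH^1$ that is a union of complete strong solutions. For a suitable $\Pc$,
\[
\|U-W\|_\sigma\le C\|\Pc(U-W)\|\qquad\text{for all } U,W\in\mathcal K.
\]
On $\mathcal K$, the low modes $\xi=\Pc U$ solve the locally Lipschitz system
\begin{equation}\label{form}
\boxed{\;\frac{\mathrm d\xi}{\mathrm dt}=-\cA\xi-\Pc\cT_{\xi+\varphi(\xi)}\bigl(\xi+\varphi(\xi)\bigr)+\Pc\mathbf f.\;}
\end{equation}
In particular, two distinct solutions in $\mathcal K$ cannot approach each other faster than every exponential.
\end{cor}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:form}}

We fix $\rho$, and take $M$ and $K_0$ from Proposition~\ref{prop:gauge}. For $K\ge K_0$, let $\chi$ be the radial retraction of $P_K\bH$ onto the ball $\{\|p\|_\sigma\le\rho\}$, and put
\[
\Psi(U):=G\bigl(\chi(P_KU)\bigr)U.
\]
Since $P_K\Psi(U)=P_KU$, the map $\Psi$ is a bijection of $\bH^s$ for $0\le s\le2$, with inverse $V\mapsto G(\chi(P_KV))^{-1}V$. Both maps are Lipschitz on bounded sets. The proof rests on two lemmas.

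\begin{lem}\label{lem:prep}
Let $\varepsilon>0$. There are $K\ge K_0$, $C_\varepsilon>0$, and a map $\mathfrak F:\bH^1\to\bH$ with bounded range, such that:
\begin{itemize}
\item[(i)] for $V_1,V_2\in\bH^1$ and $h=V_1-V_2$,
\begin{equation}\label{struct}
\mathfrak F(V_1)-\mathfrak F(V_2)=-\beta D(p)h+r,\qquad \|r\|\le\varepsilon\|h\|_1+C_\varepsilon\|h\|,
\end{equation}
where $\beta\in[0,1]$ and $p\in P_K\bH$, $\|p\|_\sigma\le\rho$, depend on $V_1$ and $V_2$;
\item[(ii)] a continuous function $U$ from an interval into $B_\rho$ solves \eqref{E} if and only if $V=\Psi(U)$ solves
\begin{equation}\label{P}\tag{$\mathcal E_{\rm prep}$}
\partial_tV+\cA V=\mathfrak F(V).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
We compute the equation for $V$ in Step 1 and estimate its right-hand side in Step 2. Step 3 extends it to the whole space. Constants denoted by $C_K$ may depend on $K,\rho,\nu,\kappa$ and $\mathbf f$.

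\medskip
{\bf Step 1.} Let $U$ solve \eqref{E} in $B_\rho$, and put $p=P_KU$. By maximal regularity, $U\in L^2_{\rm loc}(\bH^2)$ and $\partial_tU\in L^2_{\rm loc}(\bH)$. We have
\[
\dot p=N(U):=P_K(\mathbf f-\cA U-\cT_UU),\qquad \partial_tU+(\cA+\cT_p)U=\mathbf f-\cT_{JU}U.
\]
By \eqref{conj}, the function $V=G(p)U$ satisfies $\partial_tV+\cA V+D(p)V=F(V)$, where
\begin{equation}\label{F}
F(V):=-\mathcal R(p)V+G(p)\bigl(\mathbf f-\cT_{JU}U\bigr)+G'(p)[N(U)]\,U.
\end{equation}
With $U=\Psi^{-1}(V)$ and $p=P_KV$, this formula defines a bounded map $F:\Psi(B_\rho)\to\bH$.

\medskip
{\bf Step 2.} Let $U_1,U_2\in B_\rho$, and put $w=U_1-U_2$ and $h=\Psi(U_1)-\Psi(U_2)$. Since $p_1-p_2=P_Kh$, Proposition~\ref{prop:gauge}(i) gives
\[
\|w\|_s\le M\|h\|_s+C_K\|h\|,\qquad 0\le s\le1.
\]
For a unit vector $e\in P_K\bH$,
\[
|\langle\cT_{U_1}w+\cT_wU_2,e\rangle|\le|\langle w,\cT_{U_1}e\rangle|+C\|w\|\,\|U_2\|_1\|e\|_{L^\infty}\le C_K\|w\|.
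\]
Hence $\|N(U_1)-N(U_2)\|\le C_K\|w\|$. By \eqref{bil} and \eqref{tail},
\[
\|\cT_{JU_1}U_1-\cT_{JU_2}U_2\|\le\|\cT_{JU_1}w\|+\|\cT_{Jw}U_2\|\le C\rho K^{-1/8}\|w\|_1+C\rho\|w\|_{3/4}.
\]
All the other differences arising from \eqref{F} are at most $C_K\|h\|$, because $G$ and $\mathcal R$ are smooth. Thus
\[
\|F(V_1)-F(V_2)\|\le C\rho M^2K^{-1/8}\|h\|_1+C_K\|h\|_{3/4}.
\]
As $M$ does not depend on $K$, we can fix $K$ so that the first coefficient is at most $\varepsilon/8$. Interpolating in the last term, we obtain
\begin{equation}\label{Flip}
\|F(V_1)-F(V_2)\|\le\tfrac\varepsilon4\|h\|_1+C'\|h\|.
\end{equation}

\medskip
{\bf Step 3.} By \eqref{Flip}, $F$ is $1$-Lipschitz for the Hilbert norm $\bigl(\frac{\varepsilon^2}8\|h\|_1^2+2C'^2\|h\|^2\bigr)^{1/2}$ on $\bH^1$. Kirszbraun's theorem \cite{Kir34} states that a Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same constant. We extend $F$ in this way and compose with the projection onto a closed ball containing the range of $F$. This gives a bounded extension $\widetilde F$ that satisfies \eqref{Flip} with $\varepsilon/2$ and $2C'$ in place of $\varepsilon/4$ and $C'$.

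Next put $\delta:=\varepsilon/(2M)$. Let $\beta(s)$ equal $1$ for $s\le M\rho$, and $\max\{0,1-\delta\log(s/M\rho)\}$ for $s\ge M\rho$. We define
\[
\mathfrak F(V):=\widetilde F(V)-\beta(\|V\|_1)\,D\bigl(\chi(P_KV)\bigr)V.
\]
This map has bounded range, and it equals $F(V)-D(P_KV)V$ on $\Psi(B_\rho)$.

To prove (i), put $s_i=\|V_i\|_1$, $\beta_i=\beta(s_i)$ and $D_i=D(\chi(P_KV_i))$. By symmetry we may assume that $s_1\ge s_2$. Then
\[
\beta_1D_1V_1-\beta_2D_2V_2=\beta_1D_1h+(\beta_1-\beta_2)D_1V_2+\beta_2(D_1-D_2)V_2.
\]
Since $s_2|\beta_1-\beta_2|\le\delta(s_1-s_2)$, the second term has norm at most $\delta M\|h\|_1=\frac\varepsilon2\|h\|_1$. Since $\beta_2s_2\le M\rho e^{1/\delta}$, the third has norm at most a constant times $\|h\|$. This proves (i).

In particular $\mathfrak F:\bH^1\to\bH$ is globally Lipschitz, so solutions of \eqref{P} are unique. The direct implication in (ii) is Step 1. Conversely, suppose that $\Psi(U)$ solves \eqref{P}, and let $\widetilde U$ be the solution of \eqref{E} with $\widetilde U(t_0)=U(t_0)$. As long as $\widetilde U$ stays in $B_\rho$, the function $\Psi(\widetilde U)$ solves \eqref{P}, and so $\widetilde U=U$. Since $U$ stays in the open set $B_\rho$, the equality persists on the whole interval to the right of $t_0$.
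\end{proof}

We now fix the remaining constants, in the following order. We set
\begin{equation}\label{constants}
\mu:=\frac1{2M^2},\qquad \varepsilon:=\frac{c_0\mu^2}4,
\end{equation}
and take $K$, $C_\varepsilon$ and $\mathfrak F$ from Lemma~\ref{lem:prep}. We then choose $\theta\ge\gamma$ satisfying \eqref{gap}, so large that
\begin{equation}\label{theta}
P_K\bH\subset\Hc,\qquad c_0\mu^2\sqrt\theta\ge C_\varepsilon^2/(4\varepsilon).
\end{equation}
By Lemma~\ref{lem:B}, \eqref{P} generates a semiflow $S(t)$ on $\bH^{1/2}$.

\begin{lem}\label{lem:cone}
Put $\cV(h):=\|\Ps h\|_{1/2}^2-\mu^2\|\Pc h\|_{1/2}^2$. The difference $h$ of two solutions of \eqref{P} on $[t_1,t_2]$ satisfies
\begin{equation}\label{cone}
e^{2\theta t_2}\cV(h(t_2))+c_0\mu^2\int_{t_1}^{t_2}e^{2\theta t}\|h\|_1^2\dd t\le e^{2\theta t_1}\cV(h(t_1)).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{struct}, $\partial_th+\cA h+\beta D(p)h=r$ at almost every time. We take the scalar product with $\Lambda(\Ps-\mu^2\Pc)h$. The term containing $D(p)$ vanishes, by Proposition~\ref{prop:gauge}(iii). Since $\cA-\theta$ is positive on the range of $\Ps$ and negative on that of $\Pc$, condition \eqref{gap} gives
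\[
\frac12\frac{\mathrm d}{\mathrm dt}\cV(h)+\theta\cV(h)\le-c_0\mu^2\bigl(\|h\|_1^2+\sqrt\theta\,\|h\|^2\bigr)+\|r\|\,\|h\|_1.
\]
We also have $\|r\|\,\|h\|_1\le2\varepsilon\|h\|_1^2+C_\varepsilon^2\|h\|^2/(4\varepsilon)$. By \eqref{constants} and \eqref{theta}, the right-hand side above is therefore at most $-\frac12c_0\mu^2\|h\|_1^2$. An integration gives \eqref{cone}.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:main}.} In Step 1, we construct a slaving function $\Phi$ for \eqref{P} as a pullback limit. Steps 2 and 3 show that its graph is invariant and tracks all the solutions. In Step 4 we return to the variable $U$.

\medskip
{\bf Step 1.} For $\tau\ge1$ and $\xi\in\Hc$, consider the backward-forward problem
\begin{equation}\label{BF}
V\text{ solves \eqref{P} on }[-\tau,0],\qquad \Ps V(-\tau)=0,\qquad \Pc V(0)=\xi.
\end{equation}
Since $\mathfrak F$ is bounded, the continuous map $\zeta\mapsto\Pc S(\tau)\zeta$ on $\Hc$ differs from the invertible linear map $e^{-\tau\cA}$ by a bounded one. It is onto by Brouwer's theorem, so \eqref{BF} has a solution. By Duhamel's formula, $\|\Ps V(t)\|_\sigma\le m$ on $[-\tau,0]$, with $m$ independent of $\tau$ and $\xi$.

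Let $h$ be the difference of two solutions of \eqref{BF}, with data $\xi_1$ and $\xi_2$. Then $\cV(h(-\tau))\le0$, and \eqref{cone} gives
\[
\|\Ps h(0)\|_{1/2}^2+c_0\mu^2\int_{-\tau}^0e^{2\theta t}\|h\|_1^2\dd t\le\mu^2\|\xi_1-\xi_2\|_{1/2}^2.
\]
So the solution is unique, and we may put $\Phi_\tau(\xi):=\Ps V(0)$. The graph of $\Phi_\tau$ is $S(\tau)\Hc$. The last inequality and \eqref{smooth} give, with $C$ independent of $\tau$,
\begin{equation}\label{Philip}
\|\Phi_\tau(\xi_1)-\Phi_\tau(\xi_2)\|_{1/2}\le\mu\|\xi_1-\xi_2\|_{1/2},\qquad \|\Phi_\tau(\xi_1)-\Phi_\tau(\xi_2)\|_\sigma\le C\|\xi_1-\xi_2\|.
\end{equation}

Now let $V$ be any solution of \eqref{P} on $[-\tau,0]$. We apply \eqref{cone} to its difference with the solution of \eqref{BF} for $\xi=\Pc V(0)$. This yields
\begin{equation}\label{defect}
\|\Ps V(0)-\Phi_\tau(\Pc V(0))\|_{1/2}\le e^{-\theta\tau}\|\Ps V(-\tau)\|_{1/2}.
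\end{equation}
In particular, $\|\Phi_{\tau'}(\xi)-\Phi_\tau(\xi)\|_{1/2}\le me^{-\theta\tau}$ for $\tau'\ge\tau$. Hence the limit
\[
\boxed{\;\Phi(\xi):=\lim_{\tau\to\infty}\Phi_\tau(\xi)\;}
\]
exists in $\bH^{1/2}$, uniformly in $\xi$. By lower semicontinuity of the norms, $\Phi$ satisfies \eqref{Philip} and $\|\Phi(\xi)\|_\sigma\le m$. We denote its graph by $\mathcal G$.

\medskip
{\bf Step 2.} The point $S(t)(\xi+\Phi_\tau(\xi))$ lies on the graph of $\Phi_{\tau+t}$. Letting $\tau\to\infty$, we obtain $S(t)\mathcal G\subset\mathcal G$. Letting $\tau\to\infty$ in \eqref{defect}, we see that every solution of \eqref{P} that is defined and bounded on $\mathbb R$ lies on $\mathcal G$.

\medskip
{\bf Step 3.} Let $V$ solve \eqref{P} on $[0,\infty)$, and let $T>0$. As in Step 1, Brouwer's theorem gives $\zeta_T\in\Hc$ such that $W_T(t):=S(t)(\zeta_T+\Phi(\zeta_T))$ satisfies $\Pc W_T(T)=\Pc V(T)$. For $h=V-W_T$ we have $\cV(h(T))\ge0$. So \eqref{cone} gives
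\[
\mu^2\|\Pc h(0)\|_{1/2}^2+c_0\mu^2\int_0^Te^{2\theta t}\|h\|_1^2\dd t\le\|\Ps h(0)\|_{1/2}^2\le\bigl(\|V(0)\|_{1/2}+m\bigr)^2.
\]
Thus $\zeta_T$ is bounded, and it converges along a sequence $T\to\infty$. The limiting solution $W$ lies on $\mathcal G$. By \eqref{dep}, it satisfies $\int_0^\infty e^{2\theta t}\|V-W\|_1^2\dd t<\infty$. From \eqref{smooth} we conclude that
\begin{equation}\label{track}
\|V(t)-W(t)\|_\sigma\le Ce^{-\theta t},\qquad t\ge1.
\end{equation}

\medskip
{\bf Step 4.} Put $\mathfrak M:=\Psi^{-1}(\mathcal G)$. Let $U=\xi+q$, with $\xi\in\Hc$ and $q\in\Ps\bH^{1/2}$. Since $P_K\bH\subset\Hc$, the operator $G=G(\chi(P_K\xi))$ does not depend on $q$. The point $U$ belongs to $\mathfrak M$ if and only if
\begin{equation}\label{fix}
q=(\Ps G\Ps)^{-1}\Bigl(\Phi\bigl(\Pc G(\xi+q)\bigr)-\Ps G\xi\Bigr).
\end{equation}
By Proposition~\ref{prop:gauge}(i)--(ii) and \eqref{Philip}, the right-hand side is a contraction in $q$ for the norm $\|\cdot\|_{1/2}$, with constant $M^2\mu=1/2$. So \eqref{fix} has a unique solution $q=\varphi(\xi)$, and $\varphi$ is Lipschitz into $\bH^{1/2}$ on bounded sets. Inserting this in \eqref{fix} and using the second bound in \eqref{Philip}, we see that it is Lipschitz into $\bH^\sigma$ on bounded sets.

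Assertions (a) and (b) follow from Step 2 and Lemma~\ref{lem:prep}(ii). For (c), we may assume after a time shift that $U(t)\in B_\rho$ for all $t\ge0$. We apply Step 3 to $V=\Psi(U)$ and put $U_*:=\Psi^{-1}(W)$. By \eqref{track}, $\|U(t)-U_*(t)\|_\sigma\le Ce^{-\theta t}$ for $t\ge1$. Hence $U_*(t)\in B_\rho$ for large $t$, and from then on $U_*$ solves \eqref{E} by Lemma~\ref{lem:prep}(ii). \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{cor:form}.} By Lemma~\ref{lem:A}, $\mathcal K\subset B_\rho$ for some $\rho$. Then $\mathcal K\subset\mathfrak M$ by Theorem~\ref{thm:main}(b), which gives the inequality and \eqref{form}. The last assertion is Gronwall's inequality for \eqref{form}, applied backward in time. \qed

\begin{rem}
{\rm (i)} Theorem~\ref{thm:main} remains true if a bounded linear operator on $\bH$ is added to \eqref{E}, since such a term is absorbed in \eqref{F}. This covers the Coriolis force and the Ebin--Marsden viscosity $A-2(d-1)$.

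{\rm (ii)} The operators $E_n$, $\Pi$ and $T_a$ are equivariant under isometries. The proof can therefore be carried out within the fields that are invariant under a finite group. So the results hold on every closed three-manifold of constant positive curvature.

{\rm (iii)} Our constant $M$ grows exponentially with $\rho$. We make no claim that the dimension of $\mathfrak M$ is close to optimal.
\end{rem}

\section{Inertial Manifolds for Leray--Hopf Solutions: A Necessary and Sufficient Condition}\label{sec:LH}

A {\it Leray--Hopf solution} of \eqref{E} is a weak solution that is weakly continuous in $\bH$, belongs to $L^2_{\rm loc}(\bH^1)$, and satisfies the energy inequality from almost every starting time, including the initial time if there is one. Following Foias and Temam \cite{FT87}, the {\it weak global attractor} is
\[
\Aw:=\{W(0)\mid W\text{ is a Leray--Hopf solution on }\mathbb R,\text{ bounded in }\bH\}.
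\]
We use three classical facts; see \cite{FMRT01,FT87,ST83}. Their proofs rely only on the skew-symmetry of $\cT_U$, the Sobolev inequalities and the compactness of $\bH^1\subset\bH$, and they apply unchanged on the sphere.
\begin{itemize}
\item[(LH1)] Every $U_0\in\bH$ is the initial value of a Leray--Hopf solution on $[0,\infty)$. Every such solution satisfies $\|U(t)\|^2\le e^{-ct}\|U_0\|^2+C\|\mathbf f\|^2$. Likewise, $\Aw$ is bounded in $\bH$.
\item[(LH2)] Let $U_n$ be Leray--Hopf solutions with bounded initial values, and let $t_n\to\infty$. Then $U_n(t_n+\cdot)$ is bounded in $L^2_{\rm loc}(\bH^1)$. A subsequence converges in $L^2_{\rm loc}(\bH)$ to a Leray--Hopf solution that is bounded on $\mathbb R$.
\item[(LH3)] Suppose that $U(t')\in\bH^1$ and that the energy inequality holds from $t'$. Then $U$ coincides with the strong solution issued from $U(t')$ as long as the latter exists.
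\end{itemize}

\begin{thm}\label{thm:LH}
The following assertions are equivalent.
\begin{itemize}
\item[(i)] $\Aw$ is bounded in $\bH^1$.
\item[(ii)] $\Aw$ lies on the graph of a continuous map from some $\Hc$ into $\Ps\bH^1$.
\item[(iii)] For every $\gamma>0$, equation \eqref{E} has an inertial manifold with rate $\gamma$. More precisely, there are a map $\varphi:\Hc\to\Ps\bH^\sigma$, Lipschitz on bounded sets, and a bounded open set $O\subset\Hc$, such that $\Gamma:=\{\xi+\varphi(\xi)\mid\xi\in O\}$ has the following properties:
\begin{itemize}
\item[$\bullet$] $\Gamma$ contains $\Aw$;
\item[$\bullet$] the strong solutions issued from $\Gamma$ are global and stay on $\Gamma$;
\item[$\bullet$] for every Leray--Hopf solution $U$ on $[0,\infty)$, there is a strong solution $U_*$ on $\Gamma$ such that $\|U(t)-U_*(t)\|_\sigma\le Ce^{-\gamma t}$ for all large $t$.
\end{itemize}
\end{itemize}
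\end{thm}

\begin{cor}\label{cor:2D}
On $\mathbb S^2$, the MHD equations \eqref{MHD} have an inertial manifold in the sense of Theorem~\ref{thm:LH}{\rm(iii)}, for all $\nu,\kappa>0$ and all $f,g\in H$.
\end{cor}

\noindent{\bf Proof of Theorem~\ref{thm:LH}.} Clearly (iii) implies (ii). Since $\Pc\Aw$ is a bounded subset of a finite-dimensional space, (ii) implies (i).

Assume (i). In Step 1 we show that weak solutions become strong and approach $\Aw$ in $\bH^\sigma$; for asymptotic regularity results of this type, see \cite{Ros06}. In Step 2 we restrict $\mathfrak M$ to an invariant neighborhood of $\Aw$, chosen as in \cite{IKX26}.

\medskip
{\bf Step 1.} A Leray--Hopf solution that is bounded on $\mathbb R$ takes its values in $\Aw$. It is strong, by (i), (LH3) and the uniform existence time in Lemma~\ref{lem:A}. By the same lemma, $\Aw$ is bounded in $\bH^\sigma$.

We claim that for each bounded set of initial values in $\bH$ there is $T$ such that all the corresponding Leray--Hopf solutions are strong on $[T,\infty)$ and satisfy
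\begin{equation}\label{attr}
\operatorname{dist}_{\bH^\sigma}(U(t),\Aw)\le\tfrac12,\qquad t\ge T.
\end{equation}
If not, there are solutions $U_n$ and times $t_n\to\infty$ such that $\widetilde U_n:=U_n(t_n+\cdot)$ is either not strong on $[-1,1]$ or violates \eqref{attr} at $t=0$. By (LH2) and interpolation, a subsequence converges in $L^2(-3,-2;\bH^{3/4})$ to a complete bounded solution $W$. We can thus choose times $s_n\in(-3,-2)$ at which (LH3) applies to $\widetilde U_n$ and such that $\|\widetilde U_n(s_n)-W(s_n)\|_{3/4}\to0$.

By Lemma~\ref{lem:A}, for large $n$ the strong solution issued from $\widetilde U_n(s_n)$ exists on $[s_n,1]$, and its value at $t=0$ tends to $W(0)\in\Aw$ in $\bH^\sigma$. By (LH3), this solution is $\widetilde U_n$. This contradiction proves the claim.

\medskip
{\bf Step 2.} Let $\mathcal U$ be the set of all $U_0\in\bH^\sigma$ whose strong solution is global and satisfies
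\[
\sup_{t\ge0}\operatorname{dist}_{\bH^\sigma}(U(t),\Aw)<1.
\]
This set is bounded and positively invariant, and it contains $\Aw$. It is also open. Indeed, continuous dependence controls nearby solutions on $[0,T+1]$, and \eqref{attr} controls their Leray--Hopf continuations on $[T,\infty)$. By \eqref{attr} again, every Leray--Hopf solution enters $\mathcal U$.

We apply Theorem~\ref{thm:main} with $\rho:=2+\sup_{W\in\Aw}\|W\|_\sigma$, and put $\Gamma:=\mathfrak M\cap\mathcal U$. This is the part of $\mathfrak M$ above the bounded open set $O=\{\xi\mid\xi+\varphi(\xi)\in\mathcal U\}$. It is positively invariant by (a), and it contains $\Aw$ by (b). By \eqref{attr}, assertion (c) applies to every Leray--Hopf solution. The tracking solution $U_*$ is itself a Leray--Hopf solution, so it enters $\mathcal U$ and lies on $\Gamma$ from then on. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{cor:2D}.} For $d=2$, Ladyzhenskaya's inequality gives
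\[
|\langle\cT_UU,\cA U\rangle|\le C\|U\|^{1/2}\|U\|_1\|U\|_2^{3/2}.
\]
Along a strong solution, $y:=\langle\cA U,U\rangle$ therefore satisfies $\dot y\le C\|U\|^2y^2+C\|\mathbf f\|^2$. For the complete bounded solutions, (LH1) and the energy inequality bound $\|U(t)\|$ and $\int_t^{t+1}y\dd s$ by a common constant. By (LH3) and the uniform Gronwall lemma, these solutions are strong and $y$ is uniformly bounded. Thus Theorem~\ref{thm:LH}(i) holds. \qed

\appendix
\section{Well-Posedness and Smoothing for the Original and the Prepared Equations}\label{app}

Both lemmas below follow from Duhamel's formula, the singular Gronwall inequality, and the bound
\[
\|e^{-t\cA}U\|_{s+r}\le Ct^{-r/2}e^{-ct}\|U\|_s,\qquad r\ge0;
\]
see \cite[Chaps.~3 and 7]{Hen81}. We check the exponents.

\begin{lem}\label{lem:A}
Equation \eqref{E} is locally well-posed in $\bH^{3/4}$ and in $\bH^\sigma$. The existence time depends only on the norm of the initial value, and the solution map is Lipschitz on bounded sets for that time. If $U$ and $W$ are strong solutions bounded by $R$ in $\bH^{3/4}$ on $[t-1,t]$, then
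\[
\|U(t)\|_\sigma\le C_R,\qquad \|U(t)-W(t)\|_\sigma\le C_R\|U(t-1)-W(t-1)\|_{3/4}.
\]
\end{lem}

\begin{proof}
We have
\[
\|\cT_UV\|_{2s-5/2}\le C\|U\|_s\|V\|_s,\qquad 3/4\le s\le5/4.
\]
For $s=3/4$, this follows from skew-symmetry and $H^{3/4}\subset L^4$. For $s=5/4$, it follows from $H^{5/4}\subset L^{12}$ and $H^{1/4}\subset L^{12/5}$. The intermediate cases follow by bilinear interpolation.

So the nonlinearity maps $\bH^{3/4}$ into $\bH^{-1}$ and $\bH^\sigma$ into $\bH$. In both cases it loses fewer than two derivatives, which gives well-posedness. By Duhamel's formula, a bound in $\bH^s$ yields, at later times, a bound in $\bH^{s'}$ for every $s'<2s-1/2$. The same holds for differences of solutions. The successive exponents $3/4$, $15/16$, $5/4$, $7/4$ give the two estimates.
\end{proof}

\begin{lem}\label{lem:B}
For every initial value in $\bH^{1/2}$, equation \eqref{P} has a unique global solution. It is continuous in $\bH^{1/2}$ and belongs to $L^2_{\rm loc}(\bH^{3/2})\cap H^1_{\rm loc}(\bH^{-1/2})$. The difference $h$ of two solutions satisfies
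\begin{align}
\sup_{0\le t\le T}\|h(t)\|_{1/2}^2+\int_0^T\|h\|_1^2\dd t&\le C_T\|h(0)\|_{1/2}^2,\label{dep}\\
\|h(t)\|_\sigma^2&\le C\int_{t-1}^t\|h(s)\|_1^2\dd s,\qquad t\ge1.\label{smooth}
\end{align}
\end{lem}

\begin{proof}
The map $\mathfrak F:\bH^1\to\bH$ is bounded and globally Lipschitz. A contraction argument in the norm $\sup_tt^{1/4}\|V(t)\|_1$ gives the solution, and linear theory gives its regularity. The singular Gronwall inequality yields $\|h(t)\|_1\le C_Tt^{-1/4}\|h(0)\|_{1/2}$ on $(0,T]$. Inserting this in Duhamel's formula, we obtain \eqref{dep} and, since $\sigma<2$,
\[
\|h(t)\|_\sigma\le C\|h(s)\|_{1/2}\qquad\text{for }1/2\le t-s\le1.
\]
Squaring and integrating in $s$ gives \eqref{smooth}.
\end{proof}

\begin{thebibliography}{FMRT01}

\bibitem[CFT85]{CFT85} P.~Constantin, C.~Foias and R.~Temam, {\it Attractors representing turbulent flows}, Mem. Amer. Math. Soc. {\bf 53} (1985), no.~314.

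\bibitem[EKZ13]{EKZ13} A.~Eden, V.~Kalantarov and S.~Zelik, {\it Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors}, Russian Math. Surveys {\bf 68} (2013).

\bibitem[FMRT01]{FMRT01} C.~Foias, O.~Manley, R.~Rosa and R.~Temam, {\it Navier--Stokes Equations and Turbulence}, Cambridge University Press, 2001.

\bibitem[FST88]{FST88} C.~Foias, G.~R.~Sell and R.~Temam, {\it Inertial manifolds for nonlinear evolutionary equations}, J. Differential Equations {\bf 73} (1988).

\bibitem[FT87]{FT87} C.~Foias and R.~Temam, {\it The connection between the Navier--Stokes equations, dynamical systems, and turbulence theory}, in Directions in Partial Differential Equations, Academic Press, 1987.

\bibitem[GG18]{GG18} C.~G.~Gal and Y.~Guo, {\it Inertial manifolds for the hyperviscous Navier--Stokes equations}, J. Differential Equations {\bf 265} (2018).

\bibitem[Hen81]{Hen81} D.~Henry, {\it Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

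\bibitem[IKX26]{IKX26} B.~Ingimarson, I.~Kukavica and Q.~Xu, {\it Inertial manifolds for higher-order equations on the circle and the Navier--Stokes equations on the sphere}, arXiv:2612.41580.

\bibitem[Kir34]{Kir34} M.~D.~Kirszbraun, {\it \"Uber die zusammenziehende und Lipschitzsche Transformationen}, Fund. Math. {\bf 22} (1934).

\bibitem[Kos18]{Kos18} A.~Kostianko, {\it Inertial manifolds for the 3D modified-Leray-$\alpha$ model with periodic boundary conditions}, J. Dynam. Differential Equations {\bf 30} (2018).

\bibitem[KZ17]{KZ17} A.~Kostianko and S.~Zelik, {\it Inertial manifolds for 1D reaction-diffusion-advection systems. Part I}, Commun. Pure Appl. Anal. {\bf 16} (2017).

\bibitem[KZ22]{KZ22} A.~Kostianko and S.~Zelik, {\it Kwak transform and inertial manifolds revisited}, J. Dynam. Differential Equations {\bf 34} (2022).

\bibitem[Kuk03]{Kuk03} I.~Kukavica, {\it Fourier parameterization of attractors for dissipative equations in one space dimension}, J. Dynam. Differential Equations {\bf 15} (2003).

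\bibitem[Kwa92]{Kwa92} M.~Kwak, {\it Finite-dimensional inertial forms for the 2D Navier--Stokes equations}, Indiana Univ. Math. J. {\bf 41} (1992).

\bibitem[MS88]{MS88} J.~Mallet-Paret and G.~R.~Sell, {\it Inertial manifolds for reaction diffusion equations in higher space dimensions}, J. Amer. Math. Soc. {\bf 1} (1988).

\bibitem[Ros06]{Ros06} R.~Rosa, {\it Asymptotic regularity conditions for the strong convergence towards weak limit sets and weak attractors of the 3D Navier--Stokes equations}, J. Differential Equations {\bf 229} (2006).

\bibitem[ST83]{ST83} M.~Sermange and R.~Temam, {\it Some mathematical questions related to the MHD equations}, Comm. Pure Appl. Math. {\bf 36} (1983).

\bibitem[TW93]{TW93} R.~Temam and S.~Wang, {\it Inertial forms of Navier--Stokes equations on the sphere}, J. Funct. Anal. {\bf 117} (1993).

\bibitem[Wei77]{Wei77} A.~Weinstein, {\it Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. {\bf 44} (1977).

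\bibitem[Zel14]{Zel14} S.~Zelik, {\it Inertial manifolds and finite-dimensional reduction for dissipative PDEs}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 144} (2014).

\end{thebibliography}

\end{document}
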